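\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\step}[1]{\par\smallskip\noindent\textsc{#1.}\ }

\begin{document}

\title[The local convergence problem]{The local convergence problem for Pad\'e approximants and indefinite Ellis-Gohberg functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every function analytic at the origin, a subsequence of the diagonal Pad\'e approximants is shown to converge geometrically in a disc about the origin, outside a set of Hausdorff dimension zero. This proves the local form of the Baker-Gammel-Wills conjecture for convergence in measure. The same conclusion is obtained for the quotients formed from polynomial data of the twofold Ellis-Gohberg inverse problem, with no contractivity assumption. In addition, two consecutive Pad\'e approximants can be patched to give uniform convergence along a subsequence, on a fixed fraction of the disc of analyticity, and throughout the plane for meromorphic functions of arbitrary growth. An example shows that the main theorem fails for matrix functions.
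\end{abstract}

\subjclass[2020]{Primary: 41A21; Secondary: 47B35, 42C05, 30E10, 15A29}
\keywords{Pad\'e approximant, Baker-Gammel-Wills conjecture, inverse problem, Toeplitz matrix, Hankel operator, indefinite orthogonality}
\maketitle

\section{Introduction}

Throughout, $f(z)=\sum_{j\ge0}f_jz^j$ is a scalar function analytic in a neighbourhood of the origin, and $f_j=0$ for $j<0$. We attach to $f$ two sequences of rational functions. Both are obtained by solving structured linear equations built from finitely many of the $f_j$.

The first sequence comes from the twofold Ellis-Gohberg (EG) inverse problem \cite{EG92,EG03,HKS}. Let $\sW_{+,0}$ and $\sW_{-,0}$ consist of the Wiener functions on the circle $|\lambda|=1$ that contain only positive, respectively only negative, powers of $\lambda$. Write $h^*(\lambda)=\overline{h(1/\bar\lambda)}$. For $m\ge0$ put
\[
g_m(\lambda)=\sum_{j=0}^m f_{m-j}\lambda^j,\qquad
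G_m=[f_{m-i+j}]_{i\ge0,\,j\le0},\qquad
\Omega_m=\begin{bmatrix}I&G_m\\ G_m^*&I\end{bmatrix}.
\]
Thus $G_m$ is the Hankel operator of $g_m$. If $\Omega_m$ is invertible, then $g_m$ solves the twofold EG inverse problem for exactly one data set $\{\alpha_m,\beta_m,\gamma_m,\delta_m\}$; see \cite[Theorem 3.1]{HKS}. The functions $\beta_m$ and $\delta_m$ are the polynomials of degree at most $m$, in $\lambda$ and $\lambda^{-1}$ respectively, such that
\begin{equation}\label{EG}
g_m\delta_m+\beta_m\in\sW_{-,0},\qquad \delta_m+g_m^*\beta_m-1\in\sW_{+,0}.
\end{equation}
We call
\begin{equation}\label{EGquot}
\varphi_m(z)=-z^m\beta_m(1/z)/\delta_m(1/z)
\end{equation}
the $m$-th \emph{EG quotient} of $f$.

When $G_m$ is a strict contraction, $\delta_m$ has no zeros in $|\lambda|\ge1$, and the inverse problem is solved by taking the analytic part of $-\beta_m/\delta_m$; see \cite[Theorem 4.4 and Proposition 8.1]{HKS}. If this is the case for all $m$, the $\varphi_m$ are Schur's approximants \cite{Schur}, and they converge to $f$ in the unit disc. Without contractivity the polynomial inverse problem is still solved by \cite[Theorem 9.1]{HKS}, but the information on the zeros is lost. Already $\varphi_1$ can have a pole arbitrarily close to the origin. We ask whether the sequence as a whole nevertheless recovers $f$: \emph{does some subsequence converge to $f$ almost everywhere near the origin?}

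\medskip\noindent\textbf{The same problem for Toeplitz matrices.}
Choose polynomials $P_n$ and $Q_n\not\equiv0$ of degree at most $n$ such that
\begin{equation}\label{Pade}
Q_nf-P_n=O(z^{2n+1}).
\end{equation}
The quotient $\pi_n=P_n/Q_n$ does not depend on the choice. It is the $n$-th \emph{diagonal Pad\'e approximant} of $f$. If the Toeplitz matrix $[f_{n+i-j}]_{i,j=0}^n$ is invertible, the coefficients of $Q_n$ form a multiple of the first column of its inverse. So $Q_n$ is one of the two data of the Gohberg-Heinig inverse problem \cite{GH}, which serves in \cite{HKS} as the finite model of the EG problem.

For $\pi_n$ our question has a long history. Baker, Gammel and Wills \cite{BGW} conjectured in 1961 that, for $f$ meromorphic in the unit disc, a subsequence of the $\pi_n$ converges locally uniformly there, away from the poles. This was disproved by Lubinsky \cite{L03}, and for analytic $f$ by Buslaev \cite{Bus}. Convergence in measure of the full sequence is known when the singularities of $f$ form a set of logarithmic capacity zero, by the theorems of Nuttall \cite{Nut}, Pommerenke \cite{Pom} and Stahl \cite{St2}. For general $f$, Rakhmanov \cite{Rak} and Lubinsky \cite{L83} showed that the full sequence need not converge in measure even near the origin. This led to weak forms of the conjecture, in which both a subsequence and exceptional sets are allowed; see Stahl \cite{St1}. The local one, listed as unresolved in Lubinsky's survey \cite{L14}, asks for a subsequence that converges in measure or in capacity on some disc $|z|<r$, where $r$ may depend on $f$. The closest earlier result is in \cite{L95}. It says that along a subsequence the origin attracts a zero proportion of the poles. This bounds the exceptional sets in small discs, but does not make them tend to zero in a fixed disc.

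Our main theorem (Theorem \ref{thm:main}) proves the local conjecture for convergence in measure, for every $f$. The convergence is geometric, and the exceptional set has Hausdorff dimension zero. Theorem \ref{thm:EG} gives the same answer for the EG quotients.

A second weak form is Baker's patchwork conjecture \cite{Baker}, which allows finitely many subsequences to share the domain. Lubinsky \cite{L21} showed that for entire functions of finite order the better of two consecutive approximants converges uniformly along a subsequence. Theorem \ref{thm:patch} proves this for all functions meromorphic in the plane, and on a disc of universal radius for all functions analytic in the unit disc.

The proof of the main theorem has two new ingredients. The first is a dyadic estimate. It yields infinitely many indices at which two consecutive approximants are almost as far apart as their errors allow. The second is a colouring argument. Suppose that after such an index every denominator is extremely small on some disc of fixed radius, and colour each index by the position of this disc. Approximants of the same colour nearly coincide, so a long stretch of indices contains only boundedly many essentially different approximants. Since the order of contact keeps growing, the error must fall abruptly at a single step. Such a fall forces a denominator to be free of zeros near the origin.

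\medskip\noindent\textbf{Contents.}
There are eight sections, of which this introduction is the first. Section \ref{sec:prel} collects facts about polynomials and subharmonic functions. The theorems on Pad\'e approximants are stated in Section \ref{sec:Pade}, and the theorem on EG quotients in Section \ref{sec:EG}. Section \ref{sec:tow} develops the two ingredients in a form that serves both cases. The proofs are completed in Sections \ref{sec:prPade} and \ref{sec:prEG}. Section \ref{sec:matrix} deals with matrix functions.

\section{Preliminaries on polynomials and subharmonic functions}\label{sec:prel}

We write $\|F\|_s=\max_{|z|\le s}|F(z)|$ and $\|F\|=\|F\|_1$. On $\BC^2$ we use the maximum norm, and for matrices the induced norm. A ``disc of radius $t$'' is closed. If $F=O(z^\sigma)$ is analytic on $|z|\le1$, then $|F(z)|\le|z|^\sigma\|F\|$ by Schwarz's lemma. A polynomial $p$ of degree at most $n$ satisfies the classical inequalities
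\begin{gather}
\|p\|_t\le(t/s)^n\|p\|_s\qquad(0<s\le t),\label{Bern}\\
\frac1{2\pi}\int_0^{2\pi}\log|p(se^{i\theta})|\,d\theta\ \ge\ \log\|p\|_s-n\log2.\label{Mahler}
\end{gather}
We also use \eqref{Bern} for concentric discs with other centres. The next two lemmas are variants of Cartan's minimum modulus lemma.

\begin{lem}\label{lem:min}
Let $p$ be a polynomial of degree at most $j$, where $j\ge1$.
\begin{itemize}
\item[\textup{(i)}] For $0<h\le\frac12$ there is $s\in[1-h,1]$ such that $|p|\ge(h/20)^j\|p\|$ on $|z|=s$.
\item[\textup{(ii)}] If $m\ge j$ and $\deg Q\le m$, then $\|p\|\,\|Q\|\le(80m/j)^j\|pQ\|$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume $p\not\equiv0$. On $|z|=s$ we have
\[
|p(z)|\ge\|p\|\prod_\zeta\frac{\bigl|s-|\zeta|\bigr|}{1+|\zeta|},
\]
where $\zeta$ runs over the zeros of $p$. The logarithm of a factor has mean over $s\in[1-h,1]$ at least $\log(h/6e)$ if $|\zeta|\le2$, and at least $\log\frac13$ otherwise. This gives (i). For (ii) take $h=j/2m$, and note that $\|Q\|_s\ge(1-h)^m\|Q\|\ge2^{-j}\|Q\|$.
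\end{proof}

\begin{lem}\label{lem:Cartan}
Let $Q\not\equiv0$ have degree at most $n$, where $n\ge1$. Let $t>0$ and $0<d<1$. Then the set
\[
E(Q,t)=\Bigl\{z:\ \max_{|z'-z|\le t}|Q(z')|>e^n|Q(z)|\Bigr\}
\]
can be covered by discs whose radii $s_i$ satisfy $\sum s_i^d\le C_d\,t^d$, with $C_d$ depending only on $d$.
\end{lem}

\begin{proof}
Let $\mu(z,s)$ be $1/n$ times the number of zeros of $Q$ within distance $s$ of $z$. Put $A=t^{-d}\sin(\pi d)/\pi$. If $\mu(z,s)\le As^d$ for all $s>0$, then $Q(z)\ne0$, and for $|z'-z|\le t$
\[
\frac1n\log\Bigl|\frac{Q(z')}{Q(z)}\Bigr|\le\frac1n\sum_\zeta\log\Bigl(1+\frac t{|z-\zeta|}\Bigr)
=\int_0^\infty\frac{t\,\mu(z,s)}{s(s+t)}\,ds\le1.
\]
So every $z\in E(Q,t)$ is the centre of a disc whose radius $s$ satisfies $As^d<\mu(z,s)\le1$. By Vitali's covering lemma, there is a disjoint subfamily of these discs whose fivefold enlargements cover $E(Q,t)$. For this cover $\sum s_i^d\le5^d/A$.
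\end{proof}

Next let $w$ run through a sequence of positive numbers tending to infinity. A sequence $F=(F_w)$ of functions analytic on $|z|\le1$ is \emph{admissible} if $\|F_w\|\le e^{Cw}$ for some constant $C$. We use the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor}. It says that, along a subsequence, $w^{-1}\log|F_w|$ either tends to $U\equiv-\infty$ locally uniformly in $|z|<1$, or converges in $L^1_{\rm loc}$ to a subharmonic function $U$. Moreover,
\[
\limsup w^{-1}\log\|F_w\|_s\le\max_{|z|\le s}U(z)\qquad(0<s<1).
\]
Having passed to such a subsequence, we put $\nu(F)=U(0)\in[-\infty,\infty)$. This will be done for finitely many sequences only, and we do not mention the extraction each time.

\begin{lem}\label{lem:nu}
For admissible $F$ and $H$ the following hold.
\begin{itemize}
\item[\textup{(i)}] $\nu(F)=\lim_{s\to0}\limsup w^{-1}\log\|F_w\|_s=\lim_{s\to0}\liminf w^{-1}\log\|F_w\|_s$.
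\item[\textup{(ii)}] $\nu(FH)=\nu(F)+\nu(H)$.
\item[\textup{(iii)}] $\nu(F\pm H)\le\max\{\nu(F),\nu(H)\}$, with equality if $\nu(F)\ne\nu(H)$.
\end{itemize}
\end{lem}

\begin{proof}
The lower limit in (i) is at least the area mean of $U$ over $|z|\le s$, hence at least $U(0)$. The upper limit is at most $\max_{|z|\le s}U$, which tends to $U(0)$ by upper semicontinuity. Item (ii) holds because the limit functions add. The inequality in (iii) follows from (i). The case of equality follows by applying that inequality to $F=(F\pm H)\mp H$, and likewise to $H$.
\end{proof}

Finally, for pairs of polynomials $v=(P,Q)$ and $v'=(P',Q')$ we set
\begin{equation}\label{bracket}
R(v)=Qf-P,\qquad [v,v']=P'Q-PQ'=Q'R(v)-QR(v').
\end{equation}
For any third pair $y$, Cramer's rule gives
\begin{equation}\label{Cramer}
[v,v']\,y=[y,v']\,v+[v,y]\,v'.
\end{equation}

\section{The convergence theorems for Pad\'e approximants}\label{sec:Pade}

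The following theorem is our main result.

\begin{thm}\label{thm:main}
Let $f$ be analytic at the origin. Then there exist $r>0$, integers $n_1<n_2<\cdots$, and a set $E$ of Hausdorff dimension zero such that, for every $z\notin E$ with $|z|<r$,
\begin{equation}\label{mainineq}
|f(z)-\pi_{n_i}(z)|\le(|z|/r)^{2n_i+1}\quad\mbox{for all sufficiently large }i.
\end{equation}
In particular, $\pi_{n_i}\to f$ almost everywhere and in planar measure on $|z|<r$.
\end{thm}

If two consecutive approximants may be used, then no exceptional set is needed and the radius is universal.

\begin{thm}\label{thm:patch}
There is an absolute constant $r_0>0$ such that every $f$ analytic in $|z|<1$ satisfies, for infinitely many $k$,
\begin{equation}\label{patch}
\min\bigl\{|f(z)-\pi_k(z)|,\ |f(z)-\pi_{k+1}(z)|\bigr\}\le(|z|/r_0)^{2k+1}\qquad(|z|\le r_0).
\end{equation}
If $f$ is meromorphic in $\BC$ and analytic at the origin, then along a subsequence the $k$-th root of this minimum tends to zero, uniformly on compact sets that contain no poles of $f$.
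\end{thm}

\begin{rem}\label{rem:dich}
For $f$ analytic in $|z|<1$ the proof of Theorem \ref{thm:main} gives a dichotomy. Either one can take $r=r_0/2$, or a subsequence converges uniformly in some neighbourhood of the origin. We do not know whether $r$ can always be taken independent of $f$. No claim is made about convergence in logarithmic capacity, or about the whole disc of analyticity.
\end{rem}

\section{The convergence theorem for EG quotients}\label{sec:EG}

In the next theorem invertibility of $\Omega_m$ takes the place of the contractivity of $G_m$. The number of negative eigenvalues of $\Omega_m$ may be unbounded, and the radius of convergence of $f$ may be less than one.

\begin{thm}\label{thm:EG}
Let $f$ be analytic at the origin, and let $\Omega_m$ be invertible for every $m\ge0$. Then there exist $r>0$, integers $m_1<m_2<\cdots$, and a set $E$ of Hausdorff dimension zero such that, for every $z\notin E$ with $|z|<r$,
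\[
|f(z)-\varphi_{m_i}(z)|\le(|z|/r)^{m_i+1}\quad\mbox{for all sufficiently large }i.
\]
\end{thm}

\begin{rem}
We shall see that the $\varphi_m$ are produced by Schur's algorithm, with parameters that may lie on either side of the unit circle. So Theorem \ref{thm:EG} is also a convergence theorem for that algorithm without the Schur condition.
\end{rem}

\section{Towards the proofs}\label{sec:tow}

We begin with two conditions on the denominators, either of which gives the desired convergence.

\begin{lem}\label{lem:finish}
Let $f$ be analytic on $|z|\le1$. Let $P_n$ and $Q_n\not\equiv0$ be polynomials of degree at most $n$ such that $R_n=Q_nf-P_n=O(z^{\sigma_n})$, where $\sigma_n\ge n+1$. Assume one of the following.
\begin{itemize}
\item[\textup{(I)}] For every $t\in(0,1)$ there are infinitely many $n$ such that each disc of radius $t$ in $|z|\le1$ contains a point where $|Q_n|\ge e^n\|R_n\|$.
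\item[\textup{(II)}] For some $s\in(0,1)$, infinitely many $Q_n$ have no zeros in $|z|<s$.
\end{itemize}
Then there are $r>0$, a subsequence, and a set $E$ of Hausdorff dimension zero with the following property. For $|z|<r$ and $z\notin E$, the inequality
\[
|f(z)-P_n(z)/Q_n(z)|\le(|z|/r)^{\sigma_n}
\]
holds for all large $n$ in the subsequence. In case \textup{(I)} one can take $r=\frac12$. In case \textup{(II)} the inequality holds on all of $|z|<r$ for every $n$ in the subsequence.
\end{lem}

\begin{proof}
In case (I) choose increasing indices $n_i$ corresponding to $t=2^{-i}$. Put $E_i=E(Q_{n_i},2^{-i})$, and let $E$ consist of the points lying in infinitely many $E_i$. Since $\sum_i2^{-id}<\infty$ for every $d>0$, Lemma \ref{lem:Cartan} shows that $E$ has dimension zero. If $|z|<\frac12$ and $z\notin E_i$, then $Q_{n_i}(z)\ne0$ and $|Q_{n_i}(z)|\ge\|R_{n_i}\|$. Now apply Schwarz's lemma to $R_{n_i}$.

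In case (II) normalize the zero-free denominators by $Q_n(0)=1$. Then $\|Q_n\|\le(1+1/s)^n$, and $|Q_n|\ge2^{-n}$ on $|z|\le s/2$. The function $R_n$ is the tail of the Taylor series of $Q_nf$ starting at $z^{\sigma_n}$. Hence Cauchy's estimates give
\[
|R_n(z)/Q_n(z)|\le2\|f\|(2+2/s)^n|z|^{\sigma_n}\qquad(|z|\le s/2),
\]
and any sufficiently small $r$ will do.
\end{proof}

The next proposition finds consecutive pairs whose bracket is almost as large as \eqref{bracket} permits. The polynomial $D$ is needed only for meromorphic $f$.

\begin{prop}\label{prop:step}
There is an absolute constant $S>1$ with the following property. Let $D$ be a polynomial with $\|D\|=1$ such that $Df$ is analytic on $|z|\le S$. Let $v_n=(P_n,Q_n)$ be pairs of polynomials, and put $R_n=D\,R(v_n)$. Assume that for all large $n$:
\begin{itemize}
\item[\textup{(A1)}] $\deg Q_n\le n$ and $\|Q_n\|=1$;
\item[\textup{(A2)}] for $m>n$, the bracket $[v_n,v_m]$ is a power of $z$ times a polynomial of degree at most $m-n$;
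\item[\textup{(A3)}] $R_n\not\equiv0$, $R_n=O(z^n)$, and $\|R_n\|_S\le1$.
\end{itemize}
Then for infinitely many $k$ there is a number $w\ge k$ such that
\begin{equation}\label{goodstep}
\|R_k\|,\ \|R_{k+1}\|\le e^{-200w},\qquad \|[v_k,v_{k+1}]\|\ge e^{-200w-w/2}.
\end{equation}
\end{prop}

\begin{proof}
By (A3) we have $0<\|R_n\|\le S^{-n}$. So there are arbitrarily large $n$ with $\|R_l\|\le\|R_n\|$ for all $l\ge n$. Fix such an $n$, write $\|R_n\|=e^{-L}$, and put $m=\lceil2L/\log S\rceil$. Then
\[
2n\le m\le3L/\log S,\qquad \|R_m\|\le e^{-2L}.
\]
For $j\ge1$ define
\[
\Phi(j)=\max\bigl\{\|[v_a,v_b]\|:\ n\le a<b\le m,\ b-a\le j\bigr\}.
\]
Suppose $2\le b-a\le j\le m$, and let $c=\lfloor(a+b)/2\rfloor$. By \eqref{Cramer},
\[
[v_a,v_b]\,Q_c=[v_c,v_b]\,Q_a+[v_a,v_c]\,Q_b.
\]
Powers of $z$ do not affect $\|\cdot\|$. Therefore (A1), (A2) and Lemma \ref{lem:min}(ii) give
\[
\Phi(j)\le(160m/j)^j\,\Phi(\lceil j/2\rceil)\qquad(2\le j\le m).
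\]
Use this with $j=m$, and then with the powers of two that do not exceed $m$. Since $\sum_{2^l\le m}2^l\log(160m/2^l)=O(m)$, we obtain
\[
\|[v_n,v_m]\|\le C^m\Phi(1)
\]
with an absolute constant $C\ge1$.

Next, $Q_mR_n=D\,[v_n,v_m]+Q_nR_m$. Lemma \ref{lem:min}(i), applied to $Q_m$ with $h=\frac12$, yields
\[
\|R_n\|_{1/2}\le40^m\bigl(C^m\Phi(1)+e^{-2L}\bigr).
\]
The three circles theorem for the radii $\frac12,1,S$ yields
\[
\|R_n\|_{1/2}\ge\exp(-L-L\log2/\log S).
\]
If $\Phi(1)<e^{-L-L/400}$, the upper bound is at most $(80C)^me^{-L-L/400}$. Comparing the two bounds then gives $\log S\le400(\log2+3\log(80C))$. Choose $S$ so that this inequality fails. Then $\|[v_k,v_{k+1}]\|\ge e^{-L-L/400}$ for some $k$ with $n\le k<m$. Put $w=L/200$. Then \eqref{goodstep} holds, and $w\ge m>k$ because $\log S\ge600$.
\end{proof}

We shall use the pairs $v_k$ and $v_{k+1}$ as a basis in which to expand the later pairs. The following proposition describes what then happens. In it, $M$ represents the basis and the $x_j$ are the coordinate vectors.

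\begin{prop}\label{prop:alt}
Let $w$ run through a sequence tending to infinity. For each $w$, let $M$ be a $2\times2$ matrix function, analytic and invertible on $|z|\le1$, and let $x_0,x_1,\ldots$ be $\BC^2$-valued polynomials. Write $Mx_j=\begin{bmatrix}q_j&r_j\end{bmatrix}^\top$. Assume:
\begin{itemize}
\item[\textup{(B1)}] $\|M\|\le e^w$, $\|M^{-1}\|\le e^w$, and $|r_0(0)|\ge e^{-w}$;
\item[\textup{(B2)}] $\deg x_j\le j+1$ and $\|x_j\|=1$;
\item[\textup{(B3)}] for each $j$ there is an integer $\sigma\ge0$ such that $r_j=O(z^\sigma)$ and $q_{j+1}r_j-q_jr_{j+1}$ is a constant multiple of $z^\sigma$;
\item[\textup{(B4)}] there is $s_0\in(0,1)$, independent of $w$, such that for $0<s\le s_0$ and every integer $J\ge7$ some $j\in[J,4J]$ satisfies $\|r_j\|_s\le e^ws^{J/3}\|x_j\|_s$.
\end{itemize}
Then at least one of the following holds.
\begin{itemize}
\item[\textup{(i)}] For every $t\in(0,1)$, infinitely many $w$ have an index $j\in[1,w]$ such that each disc of radius $t$ in $|z|\le1$ contains a point where $|q_j|>e^{-110w}$.
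\item[\textup{(ii)}] For some $s\in(0,1)$, infinitely many $w$ have an index $j\in[1,w]$ such that $q_j$ has no zeros in $|z|<s$.
\end{itemize}
\end{prop}

\begin{proof}
We assume that (i) fails for some $t$, and derive (ii) in four steps. Throughout, $w$ is large and we pass to subsequences freely. Note that $\|q_j\|,\|r_j\|\le e^w$.

\step{Step 1} \emph{Colouring the indices.}
Fix finitely many discs of radius $t/2$ such that every disc of radius $t$ in $|z|\le1$ contains one of them. For each $j\in[1,w]$ we have $|q_j|\le e^{-110w}$ on one of these fixed discs. Choose such a disc and call it the \emph{colour} of $j$. Give the index $0$ a colour of its own.

Let $0<\eta\le1$, and let $i,j\le\eta w$ be distinct indices of the same colour. On the corresponding disc,
\[
|\det[x_i\ x_j]|=\frac{|q_ir_j-q_jr_i|}{|\det M|}\le2e^{-107w}.
\]
This determinant is a polynomial of degree at most $2\eta w+2$. By \eqref{Bern}, passing to the unit disc costs at most a factor $(4/t)^{2\eta w+2}$. Hence, if $\eta$ is small,
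\begin{equation}\label{close}
\|\det[x_i\ x_j]\|\le e^{-106w}\quad\mbox{whenever $i,j\le\eta w$ have the same colour.}
\end{equation}

For each colour consider the first index having that colour, or $\infty$ if there is none. We may assume that its ratio to $w$ has a limit in $[0,\infty]$. Call the colour \emph{early} if this limit is zero. There are finitely many colours. So, after decreasing $\eta$, every index $j\le\eta w$ has an early colour. We also arrange that $e^{-96/\eta}\le s_0$. From now on $\eta$ is fixed.

\step{Step 2} \emph{High and low indices.}
Let $j=j(w)$ be a sequence of indices with $j=o(w)$. For fixed $s\in(0,1)$, conditions (B1), (B2) and inequality \eqref{Bern} give
\[
\max\{\|q_j\|_s,\|r_j\|_s\}\ge e^{-w}\|x_j\|_s\ge e^{-w}s^{j+1}.
\]
Thus, by Lemma \ref{lem:nu}(i),
\begin{equation}\label{size}
-1\le\max\{\nu(q_j),\nu(r_j)\}\le1.
\end{equation}
Call the sequence $j$ \emph{high} if $\nu(r_j)\ge\nu(q_j)-2$, and \emph{low} otherwise. The constant sequence $0$ is high, since $\nu(r_0)\ge-1$ by (B1).

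Suppose that $i$ is high and $j$ is low. Then \eqref{size} gives $\nu(r_i)\ge-3$ and $\nu(q_j)\ge-1$. Also $\nu(q_i)\le\nu(r_i)+2$ and $\nu(r_j)<\nu(q_j)-2$. By Lemma \ref{lem:nu},
\begin{equation}\label{highlow}
\nu(q_ir_j)<\nu(q_jr_i)=\nu(q_jr_i-q_ir_j),\qquad \nu(q_jr_i)\ge-4.
\end{equation}
If $i$ and $j$ had the same colour, then \eqref{close} would give $\nu(q_jr_i-q_ir_j)\le-104$, which contradicts \eqref{highlow}.

Call an early colour high or low according to the type of its sequence of first indices. We have shown that every sequence $j=o(w)$ of constant colour has the type of that colour.

\step{Step 3} \emph{Some early colour is low.}
Apply (B4) with $s=e^{-96/\eta}$ and $J=\lfloor\eta w/4\rfloor$. We get an index $m\le\eta w$ such that
\[
\|r_m\|_s\le e^{-7w+O(1)}\|x_m\|_s,\qquad \|x_m\|_s\ge s^{m+1}\ge e^{-96w-O(1)}.
\]
The colour of $m$ is early, and we may assume that it does not depend on $w$. Let $i=o(w)$ be the first index of that colour.

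Choose an entry $\xi$ of $x_m$ with $\|\xi\|_s=\|x_m\|_s$, and let $\xi'$ be the corresponding entry of $x_i$. The vector $\xi x_i-\xi'x_m$ has entries $0$ and $\pm\det[x_i\ x_m]$. Applying $M$ and using \eqref{close}, we find on $|z|=s$ that
\[
|\xi r_i|\le|r_m|+e^{-105w}\le e^{-7w+O(1)}\|\xi\|_s.
\]
Take logarithms and average over the circle. By \eqref{Mahler}, the mean of $\log|r_i|$ is at most
\[
-7w+(m+1)\log2+O(1)\le-6w.
\]
Circle means of a subharmonic function increase with the radius. So the area mean of $w^{-1}\log|r_i|$ over $|z|\le s$ is at most $-6$. Passing to the limit and using the sub-mean inequality, we get $\nu(r_i)\le-6$. By \eqref{size}, $\nu(q_i)\ge-1$. Hence $i$ is low.

\step{Step 4} \emph{The step from high to low.}
The index $0$ has a high colour, the index $i$ has a low colour, and all indices in between have early colours. So for each $w$ there is $j<i$ such that $j$ has a high colour and $j+1$ has a low colour. We may assume that these two colours do not depend on $w$. By Step 2, the sequence $j$ is high and the sequence $j+1$ is low.

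Put $W=q_{j+1}r_j-q_jr_{j+1}$. By \eqref{highlow},
\[
\nu(q_jr_{j+1})<\nu(W),\qquad\nu(W)\ge-4.
\]
In particular $\|W\|\ge e^{-5w}$. By (B3), $W$ is a monomial and $r_j/W$ is analytic on $|z|\le1$. Therefore
\[
H=q_{j+1}\,\frac{r_j}{W}-1=\frac{q_jr_{j+1}}{W}
\]
is analytic on $|z|\le1$, and $\|H\|\le e^{7w}$. Lemma \ref{lem:nu}(ii) gives $\nu(H)<0$. By Lemma \ref{lem:nu}(i), $H$ tends to zero uniformly on a fixed disc about the origin. On that disc the product of the analytic functions $q_{j+1}$ and $r_j/W$ has no zeros. Hence $q_{j+1}$ has none, and (ii) holds.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:patch}}\label{sec:prPade}

If $f$ is rational, then $\pi_n=f$ for large $n$. So we assume that $f$ is not rational. Pad\'e approximation commutes with the substitution $z\mapsto\rho z$, which we use to rescale $f$. The argument has three parts.

\step{Part 1} \emph{The conditions \textup{(A1)--(A3)}.}
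Put $T=2S^2$. Suppose that $D$ is a polynomial with $\|D\|=1$ and that $Df$ is analytic on $|z|\le T$. Let $v_n=(P_n,Q_n)$ satisfy \eqref{Pade} with $\|Q_n\|=1$, and put $R_n=D\,R(v_n)$. Condition (A1) is clear.

For $m>n$ the polynomial $[v_n,v_m]$ has degree at most $n+m$, and by \eqref{bracket} it is $O(z^{2n+1})$. This classical observation gives (A2). It also shows that $[v_n,v_{n+1}]$ is a constant multiple of $z^{2n+1}$.

For $n\ge\deg D$, the function $R_n$ is the tail of the Taylor series of $Q_nDf$ starting at $z^{2n+1}$. Hence
\[
\|R_n\|_S\le\|Df\|_T\,T^n\sum_{l>2n}(S/T)^l\le2^{-n}\|Df\|_T,
\]
and (A3) holds. Proposition \ref{prop:step} provides infinitely many $k$, and numbers $w\ge k$, that satisfy \eqref{goodstep}.

\step{Part 2} \emph{Proof of Theorem \textup{\ref{thm:patch}}.}
Let $0<|z|\le1$ and $D(z)\ne0$. We have $D\,[v_k,v_{k+1}]=Q_{k+1}R_k-Q_kR_{k+1}$. Together with \eqref{goodstep} and Schwarz's lemma, this gives
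\[
\max\{|Q_k(z)|,|Q_{k+1}(z)|\}\ge\tfrac12e^{-w/2}|D(z)|.
\]
Since $f-\pi_n=R_n/(DQ_n)$, it follows that
\begin{equation}\label{patchD}
\min\bigl\{|f(z)-\pi_k(z)|,\ |f(z)-\pi_{k+1}(z)|\bigr\}\le|z|^{2k+1}/|D(z)|^2.
\end{equation}
At $z=0$ the left hand side vanishes, because $f-\pi_k=O(z^{k+1})$.

If $f$ is analytic in $|z|<1$, apply \eqref{patchD} to $f(r_0z)$ with $r_0=1/(3S^2)$ and $D=1$. This proves \eqref{patch}.

Let $f$ be meromorphic in $\BC$. Exhaust the complement of its poles by compact sets $K_i\subset\{|z|\le\sqrt i\}$. Apply \eqref{patchD} to $f(\rho z)$ with $\rho$ equal to the integer $i$, taking $D$ to vanish exactly at the poles of that function in $|z|\le T$. For infinitely many $k$ the minimum in \eqref{patch} is then at most $(2/i)^k$ on $K_i$. Choose one such $k=k_i$ for each $i$, with the $k_i$ increasing. This gives the required subsequence.

\step{Part 3} \emph{Proof of Theorem \textup{\ref{thm:main}}.}
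After rescaling, $f$ is analytic on $|z|\le T$, and we take $D=1$. Let $k$ and $w$ be as in Part 1, with $k$ large. For $n\ge k$ put
\[
\hat v_n=\begin{bmatrix}Q_n\\ e^{200w}z^{-2k-1}R_n\end{bmatrix},\qquad
X_n=z^{-2k-1}\begin{bmatrix}[v_n,v_{k+1}]\\ [v_k,v_n]\end{bmatrix},\qquad
M=\begin{bmatrix}\hat v_k&\hat v_{k+1}\end{bmatrix}.
\]
Write $[v_k,v_{k+1}]=\kappa z^{2k+1}$, where $\kappa\ne0$. By \eqref{Cramer}, $MX_n=\kappa\hat v_n$. The vector $X_{k+j}$ is therefore nonzero, and it is a polynomial of degree at most $j$. Put $x_j=X_{k+j}/\|X_{k+j}\|$. Then $Mx_j$ is a nonzero constant multiple of $\hat v_{k+j}$.

We check the hypotheses of Proposition \ref{prop:alt}. By \eqref{goodstep}, the entries of $M$ are bounded by one, and $\det M$ is a constant of modulus at least $e^{-w/2}$. The lower right entry of $M$ vanishes at the origin. So the lower left entry has modulus at least $e^{-w/2}$ there. Since $x_0$ is a unimodular multiple of the first unit vector, (B1) follows. Condition (B2) is clear, and (B3) holds with $\sigma=2j$. For (B4) take $j=J$. Indeed, by \eqref{Bern},
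\[
\|r_J\|_s\le e^ws^{2J}\le e^ws^J\|x_J\|_s.
\]

Suppose alternative (i) of Proposition \ref{prop:alt} holds, and put $n=k+j\le2w$. At the points provided by (i),
\begin{equation}\label{toI}
\frac{|Q_n|}{\|R_n\|}=e^{200w}\frac{|q_j|}{\|r_j\|}\ge e^{89w}\ge e^n.
\end{equation}
So condition (I) of Lemma \ref{lem:finish} is satisfied. If alternative (ii) holds, then condition (II) is satisfied. Lemma \ref{lem:finish}, with $\sigma_n=2n+1$, now proves Theorem \ref{thm:main} and the dichotomy in Remark \ref{rem:dich}. \qed

\section{Proof of Theorem \ref{thm:EG}}\label{sec:prEG}

The EG quotients have only half the order of contact of the Pad\'e approximants. So the degree bound \eqref{Bern} no longer gives (A3) and (B4). We compensate by using the symmetry in the unit circle that comes from the selfadjointness of $\Omega_m$. The proof has four parts.

\step{Part 1} \emph{Schur's recursion.}
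We construct pairs $v_m=(P_m,Q_m)$ for $m\ge-1$. We write $v_m^\#=z^{m+1}(Q_m^*,P_m^*)$, where $p^*(z)=\overline{p(1/\bar z)}$. The pairs will satisfy
\begin{equation}\label{orders}
R(v_m)=O(z^{m+1}),\qquad R(v_m^\#)=-c_mz^{m+1}+O(z^{m+2}),
\end{equation}
with $c_m$ real and nonzero. Start with $v_{-1}=(0,1)$, $v_{-1}^\#=(1,0)$ and $c_{-1}=1$. Given $v_{m-1}$, define $\chi_m$ by $R(v_{m-1})=\chi_mc_{m-1}z^m+O(z^{m+1})$. Define $v_m$ by the first of the formulas
\begin{equation}\label{rec}
v_m=v_{m-1}+\chi_mv_{m-1}^\#,\qquad v_m^\#=z\,(v_{m-1}^\#+\bar\chi_mv_{m-1}).
\end{equation}
The second formula follows from the first. We obtain \eqref{orders} with $c_m=(1-|\chi_m|^2)c_{m-1}$. By induction, $P_m$ and $Q_m$ have degree at most $m$ for $m\ge0$, and
\[
Q_m(0)=1,\qquad [v_m,v_m^\#]=c_mz^{m+1}.
\]

It remains to see that $c_m\ne0$. Put $\delta(\lambda)=Q_m(1/\lambda)$ and $\beta(\lambda)=-\lambda^mP_m(1/\lambda)$. Let $z=1/\lambda$, and let $f^{[m]}$ be the Taylor polynomial of $f$ of degree $m$. Then
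\[
g_m\delta+\beta=z^{-m}(f^{[m]}Q_m-P_m),\qquad \delta^*+g_m\beta^*=Q_m^*-f^{[m]}P_m^*.
\]
So \eqref{orders} says that $g_m\delta+\beta\in\sW_{-,0}$ and $\delta+g_m^*\beta-c_m\in\sW_{+,0}$. If $c_m$ were zero, the coefficients of $\beta$ and $\delta$ would form a nonzero vector in the kernel of $\Omega_m$. Thus $c_m\neq0$. Moreover, $\beta/c_m$ and $\delta/c_m$ solve \eqref{EG}, so $\varphi_m=P_m/Q_m$.

We record one more consequence of \eqref{rec}. By induction on $j\ge0$, for each $k\ge0$ there are polynomials $a,b$ of degree at most $j$ such that
\begin{equation}\label{ab}
v_{k-1+j}=a\,v_{k-1}+b\,v_{k-1}^\#,\qquad v_{k-1+j}^\#=z^j(b^*v_{k-1}+a^*v_{k-1}^\#).
\end{equation}

\step{Part 2} \emph{Symmetric pairs.}
Put $u_n=v_{n-1}+v_{n-1}^\#$. By \eqref{orders},
\[
R(u_n)=c_{n-1}(\chi_n-1)z^n+O(z^{n+1}).
\]
This is not identically zero, because $|\chi_n|\ne1$. By \eqref{ab}, for $m>n$ the bracket $[u_n,u_m]$ is $z^n$ times a polynomial of degree at most $m-n$. From \eqref{rec} we get $u_{n+1}=(1+\bar\chi_nz)v_{n-1}+(\chi_n+z)v_{n-1}^\#$, and hence
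\begin{equation}\label{uu}
[u_n,v_n]=c_{n-1}(\chi_n-1)z^n,\qquad [u_n,u_{n+1}]=c_{n-1}(\chi_n-1)z^n(1-\omega_nz),
\end{equation}
where $\omega_n=(1-\bar\chi_n)/(1-\chi_n)$ has modulus one.

Choose $\rho>0$ so small that $\rho_0=4S^2\rho\le1$ and $f$ is analytic on $|z|\le\rho_0$. Write $u_n=(P,Q)$ and $N(s)=\max\{\|P\|_s,\|Q\|_s\}$. Both polynomials have degree at most $n$, and $P=z^nQ^*$. So $\log(s^{-n/2}N(s))$ is an even convex function of $\log s$, and is therefore nonincreasing for $s\le1$. Thus $N(\rho_0)\le(2S)^nN(\rho)$. Schwarz's lemma now gives
\[
\|R(u_n)\|_{S\rho}\le(4S)^{-n}(1+\|f\|_{\rho_0})N(\rho_0)\le2^{-n}(1+\|f\|_{\rho_0})N(\rho).
\]
Put $\mu_n=\|Q\|_\rho$. Since $P=Qf-R(u_n)$, the last estimate shows that $N(\rho)=O(\mu_n)$. Hence $\|R(u_n)\|_{S\rho}\le\mu_n$ for large $n$.

We conclude that the pairs $\tilde u_n=u_n/\mu_n$ satisfy (A1)--(A3), with $D=1$, as functions of the variable $z/\rho$. From here on the results of Section \ref{sec:tow} are applied in that variable, while all norms are written in terms of $z$. Proposition \ref{prop:step} gives infinitely many $k$, and numbers $w\ge k$, such that
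\begin{equation}\label{goodu}
\|R(\tilde u_k)\|_\rho,\ \|R(\tilde u_{k+1})\|_\rho\le e^{-200w},\qquad
\|[\tilde u_k,\tilde u_{k+1}]\|_\rho\ge e^{-200w-w/2}.
\end{equation}

\step{Part 3} \emph{The conditions \textup{(B1)--(B3)}.}
For a pair $y=(P,Q)$ with $R(y)=O(z^k)$ put
\[
\hat y=\begin{bmatrix}Q\\ e^{200w}(z/\rho)^{-k}R(y)\end{bmatrix},\qquad
X(y)=z^{-k}\begin{bmatrix}[y,\tilde u_{k+1}]\\ [\tilde u_k,y]\end{bmatrix}.
\]
Let $M$ be $(1-\omega_kz)^{-1}$ times the matrix with columns $\hat u_k/\mu_k$ and $\hat u_{k+1}/\mu_{k+1}$. By \eqref{Cramer} and \eqref{uu}, $MX(y)$ is a nonzero constant multiple of $\hat y$. Put
\[
y_0=u_k,\qquad y_j=v_{k-1+j}\quad(j\ge1),\qquad x_j=X(y_j)/\|X(y_j)\|_\rho.
\]

On $|z|\le\rho$ we have $\frac12\le|1-\omega_kz|\le2$. So by \eqref{uu} and \eqref{goodu}, the entries of $M$ are bounded by $2$ there, and $|\det M|\ge e^{-w/2}/4$. The lower right entry of $M$ vanishes at the origin, and $x_0(0)$ is a multiple of the first unit vector of norm $1/(1+\rho)$. Thus (B1) holds for large $k$.

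A direct computation gives
\begin{equation}\label{Xab}
X(av_{k-1}+bv_{k-1}^\#)=c_{k-1}
\begin{bmatrix}\bigl(a(\chi_k+z)-b(1+\bar\chi_kz)\bigr)/\mu_{k+1}\\ (b-a)/\mu_k\end{bmatrix}.
\end{equation}
Together with \eqref{ab} this proves (B2). Finally, (B3) holds with $\sigma=j$. This follows from \eqref{orders}, the first identity in \eqref{uu}, and the identity $[v_m,v_{m+1}]=\chi_{m+1}c_mz^{m+1}$.

\step{Part 4} \emph{The condition \textup{(B4)}.}
Put $X_j=X(v_{k-1+j})$ and $Y_j=X(v_{k-1+j}^\#)$. By \eqref{rec},
\begin{equation}\label{XY}
X_{j+1}=X_j+\chi Y_j,\qquad Y_{j+1}=z(Y_j+\bar\chi X_j),\qquad\mbox{where }\chi=\chi_{k+j}.
\end{equation}
Let $\xi_1,\xi_2$ be the entries of $X_j$. By \eqref{ab} and \eqref{Xab}, the entries of $Y_j$ are $-z^{j+1}\xi_1^*$ and $-z^j\xi_2^*$. Fix $0<\tau<4^{-6}$, and put
\[
A_j=\|X_j\|_\tau,\qquad B_j=\|Y_j\|_\tau,\qquad N_j=\|X_j\|_1=\|Y_j\|_1.
\]
These numbers are positive. The three circles theorem for the radii $\tau,1,1/\tau$ gives
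\begin{equation}\label{AB}
A_jB_j\ge\tau^{j+1}N_j^2.
\end{equation}

We claim that $4A_j>B_j$ for some $j\in[J,4J]$. Suppose not, and let $J\le j<4J$. Then \eqref{XY} gives
\[
B_{j+1}\le\tau(1+|\chi|/4)B_j,\qquad |\chi|B_j\le A_j+A_{j+1}\le(B_j+B_{j+1})/4.
\]
These inequalities force $|\chi|\le\frac12$. Hence $B_{j+1}\le2\tau B_j$ and $N_{j+1}\ge N_j/2$. Since $B_J\le N_J$, we obtain $B_{4J}\le(4\tau)^{3J}N_{4J}$. By \eqref{AB} it follows that $\tau^{4J+1}\le(4\tau)^{6J}$, which is false for $\tau<4^{-6}$. The claim is proved.

For the index $j$ in the claim, \eqref{AB} yields $A_j\ge\frac12\tau^{(j+1)/2}N_j$. Take $\tau=s\rho$ with $0<s\le s_0=(\rho/4)^6$. Since $\|X_j\|_\rho\le N_j$, we have
\[
\|x_j\|_{s\rho}\ge\tfrac12(s\rho)^{(j+1)/2},\qquad \|r_j\|_{s\rho}\le e^ws^j.
\]
For $j\ge7$ we have $(j-1)/2\ge j/3+(j+1)/12$. Therefore
\[
\frac{\|r_j\|_{s\rho}}{\|x_j\|_{s\rho}}\le2e^ws^{j/3}\bigl(s^{1/12}\rho^{-1/2}\bigr)^{j+1}\le e^ws^{J/3},
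\]
which is (B4).

Now Proposition \ref{prop:alt} applies. An index $j\in[1,w]$ corresponds to the pair $v_m$ with $m=k-1+j\in[k,2w]$. At the points provided by alternative (i) we have $|Q_m|\ge e^{89w}\|R(v_m)\|_\rho\ge e^m\|R(v_m)\|_\rho$, as in \eqref{toI}. So alternative (i) gives condition (I) of Lemma \ref{lem:finish} for the pairs $v_m$, and alternative (ii) gives condition (II). That lemma, with $\sigma_m=m+1$, completes the proof. \qed

\section{The matrix case}\label{sec:matrix}

The inverse theorems in \cite{GH,HKS} hold for matrix functions. We show that Theorem \ref{thm:main} does not. Let $F=\operatorname{diag}(f^{(0)},f^{(1)})$. Suppose that $P$ and $Q$ are matrix polynomials of degree at most $n$, with $\det Q\not\equiv0$ and $FQ-P=O(z^{2n+1})$. Comparing entries with \eqref{Pade}, we see that $PQ^{-1}=\operatorname{diag}(\pi_n^{(0)},\pi_n^{(1)})$, where $\pi_n^{(0)}$ and $\pi_n^{(1)}$ are the scalar approximants. So it suffices to find two functions with no common convergent subsequence. We adapt the familiar construction of divergent Pad\'e sequences; cf.\ \cite{Rak,L83}.

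\begin{prop}
There are functions $f^{(0)}$ and $f^{(1)}$, analytic in $|z|<1$, such that every neighbourhood of the origin contains a disc on which $\max\{|\pi_n^{(0)}|,|\pi_n^{(1)}|\}\to\infty$ uniformly as $n\to\infty$.
\end{prop}

\begin{proof}
For integers $i\ge1$ put
\[
\psi_i(z)=2^{-(i+3)2^{i+4}}\,\frac{z^{2^i}}{1-2^iz}.
\]
For $l\ge3$ put $N=4^l$, $m_i=N/2^{i+4}$, and $h_l=\sum_{i=1}^{2l-4}\psi_i^{m_i}$. Each Taylor coefficient of $\psi_i^{m_i}$ of index less than $N$ has modulus at most
\[
2^{-(i+3)N}\,2^{N+m_i}\,2^{iN}\le2^{-N}.
\]
Let $p_l$ be the Taylor polynomial of $h_l$ of degree $N-1$. Its coefficients are bounded by one, and it contains only powers $z^j$ with $4^{l-2}\le j<4^l$. Let $f^{(0)}$ be the sum of the $p_l$ with $l$ even, and $f^{(1)}$ the sum of those with $l$ odd. Both functions are analytic in $|z|<1$.

Let $F_l$ be $h_l$ plus the sum of the earlier $p_{l'}$ with $l'\equiv l\pmod2$. This is a rational function whose numerator and denominator have degree at most $N/8$. It differs from the function $f^{(0)}$ or $f^{(1)}$ of the same parity by $O(z^N)$. So $F_l$ is the $n$-th Pad\'e approximant of that function for $4^l/8\le n<4^l/2$. These ranges cover all large $n$.

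Fix $i$. Close to $2^{-i}$ there is a disc on which $|\psi_i|\ge2$ and $|\psi_{i'}|\le1$ for all $i'\ne i$. On this disc $|F_l|\ge2^{m_i}-2l-O(1)$, which tends to infinity with $l$.
\end{proof}

\end{document}
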